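\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lp}{(-\Delta_p)^s}
\newcommand{\Wo}{W^{s,p}_0(\Omega)}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Extremal solutions for the fractional $p$-Laplacian]{Boundedness of extremal solutions for the fractional $p$-Laplacian with general nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for $(-\Delta_p)^s u=f(u)$ in a bounded $C^3$ domain of $\mathbb R^n$, with $f$ positive and nondecreasing. We prove that minimal solutions satisfy a global H\"older estimate with constants independent of $f$ in three cases: when $n<sp+2$; when $p\le2$ and $n<5sp$; and when $p\ge2$, $s$ is close to $1$, and $n<p+4p/(p-1)$. The last bound is the optimal one for the $p$-Laplacian.

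It follows that, in these dimensions, the extremal solution is bounded for every superlinear $f$ in this class. Neither $f$ nor the domain has to be convex. For $p\ne2$, earlier results required either a prescribed behavior of $f$ at infinity, or a convexity condition together with $p>2$ and $n<sp^2/(p-1)$.
\end{abstract}

\maketitle

\section{Introduction and results}

A well-known question of Brezis \cite{Br} asks in which dimensions the extremal solution of $-\Delta u=\lambda f(u)$ is bounded, whatever the superlinear nonlinearity $f$ is. Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved that, for convex $f$, the answer is $n\le 9$. For the $p$-Laplacian, Cabr\'e, Miraglio, and Sanch\'on \cite{CMS} obtained interior regularity, and boundedness in strictly convex domains, when
\begin{equation}\label{local}
n<p+\frac{4p}{p-1}\quad\text{if }p\ge2,\qquad\qquad n<5p\quad\text{if }1<p<2 .
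\end{equation}
The first condition cannot be improved \cite{GPP}.

Here we address this question for an operator which is both nonlinear and nonlocal. Let $n\ge2$, $p>1$, $s\in(0,1)$, and
\[
\Lp u(x):=\mathrm{p.v.}\int_{\R^n}|u(x)-u(y)|^{p-2}\big(u(x)-u(y)\big)K(x-y)\,dy,\qquad K(z):=\frac{1-s}{|z|^{n+sp}} .
\]
In a bounded domain $\Omega\subset\R^n$ we study
\begin{equation}\label{P}
\Lp u=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega,
\end{equation}
where
\begin{equation}\label{f}
f:[0,\infty)\to(0,\infty)\ \text{ is continuous and nondecreasing.}
\end{equation}
We write $\Wo$ for the functions of $W^{s,p}(\R^n)$ which vanish outside $\Omega$. By a \emph{solution} we always mean a nonnegative weak solution in $\Wo\cap L^\infty(\Omega)$. A solution is \emph{minimal} if it lies below every other one.

Our main theorem controls a minimal solution, up to the boundary, by its $L^1$ norm.

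\begin{theorem}\label{main}
Let $n\ge2$, $p>1$, and $s\in(0,1)$ satisfy one of the following conditions:
\begin{itemize}
\item[(a)] $n<sp+2$;
\item[(b)] $p\le2$ and $n<5sp$;
\item[(c)] $p\ge2$, $n<p+\frac{4p}{p-1}$, and $s>s_0$, for a certain $s_0<1$ depending only on $n$ and $p$.
\end{itemize}
Let $\Omega\subset\R^n$ be a bounded $C^3$ domain, let $f$ satisfy \eqref{f}, and let $u$ be the minimal solution of \eqref{P}.

Then,
\begin{equation}\label{mainest}
\|u\|_{C^\alpha(\R^n)}+[u]_{W^{s,p}(\R^n)}\le C\|u\|_{L^1(\Omega)},
\end{equation}
where $\alpha>0$ depends only on $n$, $s$, $p$, and $C$ depends only on $n$, $s$, $p$, $\Omega$.
\end{theorem}

The constants do not depend on $f$. Condition (a) covers all $s$ and $p$ in the plane. Conditions (b) and (c) together cover, for $s$ near $1$, every pair $(n,p)$ in \eqref{local}.

One part of the proof is an estimate which is valid in all dimensions.

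\begin{theorem}\label{energy}
Let $n\ge2$, $p>1$, and $s\in(0,1)$ be arbitrary, and let $\Omega$, $f$, and $u$ be as in Theorem~\ref{main}.

Then,
\begin{equation}\label{energyest}
\|f(u)\|_{L^1(\Omega)}^{1/(p-1)}+[u]_{W^{s,p}(\R^n)}\le C\|u\|_{L^\infty(\Omega)},
\end{equation}
where $C$ depends only on $n$, $s$, $p$, $\Omega$.
\end{theorem}

\subsection{Extremal solutions. Previous work}

Suppose that $f$ satisfies \eqref{f} and
\begin{equation}\label{super}
f\in C^1([0,\infty)),\qquad \lim_{t\to\infty}f(t)/t^{p-1}=\infty .
\end{equation}
Replace $f$ by $\lambda f$ in \eqref{P}. Zhang \cite{Zh} proved that there is $\lambda^\star\in(0,\infty)$ such that a minimal solution $u_\lambda$ exists for $0<\lambda<\lambda^\star$, and no solution exists for $\lambda>\lambda^\star$. The functions $u_\lambda$ are stable and nondecreasing in $\lambda$. Their limit $u^\star$ as $\lambda\uparrow\lambda^\star$ is the \emph{extremal solution}.

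\begin{corollary}\label{extremal}
Let $n$, $s$, $p$, and $\Omega$ be as in Theorem~\ref{main}, and let $f$ satisfy \eqref{f} and \eqref{super}.

Then, $u^\star$ is bounded. It belongs to $\Wo\cap C^s(\R^n)$ and solves the problem with $\lambda=\lambda^\star$.
\end{corollary}

For $p\neq2$, the earlier results that we know are those of \cite{Zh}. They hold in $C^{1,1}$ domains and give $u^\star\in L^\infty(\Omega)$
\begin{itemize}
\item for $n<sp+\frac{sp}{p-1}$, if $p\ge2$ and $(f-f(0))^{1/(p-1)}$ is convex;
\item for $n<sp+\frac{4sp}{p-1}$, if $f$ satisfies a convexity condition and $ff''/(f')^2$ has a limit at infinity larger than $\frac{p-2}{p-1}$;
\item in a range depending on $m$, if $f$ behaves like $t^m$ at infinity.
\end{itemize}
Only the first result leaves the growth of $f$ free, and its range is contained in (a). For instance, when $p=3$ and $s$ is close to $1$ it gives $n\le4$, whereas Corollary~\ref{extremal} gives $n\le8$ without convexity. For $p<2$ there was no result of this type.

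More is known when $p=2$. Ros-Oton and Serra \cite{RS} treated convex nonlinearities for $n<4s$, and Cabr\'e and Sanz-Perela \cite{CSP} the case $s=1/2$, $n\le4$. Xiao \cite{Xi} has recently reached the optimal range of $n$ and $s$ for convex $f$, with global bounds in convex domains. These works use the linearity of the operator.

We do not claim that our ranges are optimal for a given $s<1$. By \cite{Xi}, conditions (a) and (b) can be relaxed when $p=2$ and $f$ and $\Omega$ are convex. Also, our estimates concern minimal solutions, and not all stable solutions.

\subsection{Outline of the proofs}

We use the notation
\[
\sigma:=sp,\qquad a:=n-\sigma,\qquad G(t):=|t|^p/p,\qquad \delta v:=v(x)-v(y),\qquad F(t):=\int_0^tf,
\]
\[
g_v(x):=\int_{\R^n}G(\delta v)K(x-y)\,dy,\qquad \E(v):=\frac12\int_{\R^n} g_v,\qquad E(v):=\E(v)-\int_{\R^n}F(v).
\]
In double integrals, $K$ stands for $K(x-y)$. Every solution satisfies
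\begin{equation}\label{FE}
\int F(u)\le\int uf(u)=p\,\E(u).
\end{equation}

We work with solutions $u$ for which there is $\ep_0>0$ such that
\begin{equation}\label{M}
E(u)\le E(w)\qquad\text{for all }w\in\Wo\text{ with }0\le w\le u+\ep_0 .\tag{M}
\end{equation}
No estimate will depend on $\ep_0$. Minimal solutions are limits of solutions with this property, and so it suffices to treat the latter. There are four steps.

$\bullet$ \textbf{Step 1.} We deform $u$ along rays with velocity $|x|^{-b/2}x$, where $b$ is slightly larger than $a$. This corresponds to the test function $|x|^{-b/2}\,x\cdot\nabla u$ used in \cite{CFRS,CMS,CSP}. We place all derivatives on the kernel, so that no differentiability of $u$ is needed. The Jacobian of the deformation is chosen to produce an upper bound for $\int|x|^{-b}F(u)$ by a functional $Q_b(u)$ which does not involve $f$. We also keep the energy gained by passing to the maximum and the minimum of two competitors. This device comes from nonlocal minimal surfaces \cite{SV,CSV}, and a related interaction term is used in \cite{Xi}.

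$\bullet$ \textbf{Step 2.} We show that $Q_b(v)$ is at most a small multiple of $\int|x|^{-b}g_v$, for every function $v$. This is where (a), (b), and (c) enter. In case (a) the gain from Step 1 cancels the kernel of $Q_b$, except at distant pairs of points. In case (b) we write $|t|^p$ as an integral of squares, following Schoenberg \cite{Sc}. This reduces the claim to the computation which gives the range $n<10s$ in the weighted estimate of \cite[Section~2]{CSP}. In case (c) we use Clarkson's inequality to reduce the claim to the local computation of \cite{CMS}.

$\bullet$ \textbf{Step 3.} Comparison with $(s,p)$-harmonic replacements bounds $\int|x|^{-b}g_u$ by $\int|x|^{-b}F(u)$. Together with the first two steps, this gives $\|u\|_{C^\alpha}\le C\E(u)^{1/p}$.

$\bullet$ \textbf{Step 4.} An inward displacement of $u$ bounds $u/\dist(\cdot,\partial\Omega)^s$ in $L^p(\partial\Omega)$. A barrier argument then gives \eqref{energyest}, and \eqref{mainest} follows by interpolation.

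\subsection{Plan of the article}
Sections \ref{S2} to \ref{S5} contain Steps 1 to 4, in this order. In Section~\ref{S6} we approximate minimal solutions and prove the results stated above. Appendix~\ref{App} states the facts (A1)--(A4) that we take from the literature, and proves a decay estimate for $(s,p)$-harmonic functions.

\section{A weighted estimate for the potential energy}\label{S2}

We first define the functional $Q_b$. Fix $0<\mu\le1$ and $0\le b\le n-\sigma/2$. For a smooth radial function $\eta$ on $\R^n\setminus\{0\}$, and $\lambda$ near $0$, set
\[
\Phi_\lambda(x):=\Big(1+n\lambda\eta+\frac n2\mu\lambda^2\eta^2\Big)^{1/n}x .
\]
The Jacobian of this map is exactly
\begin{equation}\label{jac}
J_\lambda=1+\lambda\dv(\eta x)+\frac\mu2\lambda^2\dv(\eta^2x).
\end{equation}

Let $\varrho:=|x-y|/(|x|+|y|)$. We call $\omega(x,y)$ a \emph{multiplier} if it is symmetric, homogeneous of degree $0$, of class $C^2$ where $x$, $y$, $x-y$ are nonzero, and
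\begin{equation}\label{mult}
0\le\omega\le1,\qquad |(x\cdot\nabla_x)^i(y\cdot\nabla_y)^j\omega|\le C\varrho^{\,2-i-j}\quad\text{for }i,j\in\{0,1\}.
\end{equation}
Given a multiplier, define
\begin{equation}\label{Meta}
\begin{split}
M_\eta(x,y):={}&\partial_\lambda^2\big|_{\lambda=0}\Big[K\big(\Phi_\lambda(x)-\Phi_\lambda(y)\big)J_\lambda(x)J_\lambda(y)\Big]\\
&-4\sum_{i,j}\partial_{x_i}\partial_{y_j}\big[x_iy_j\,\eta(x)\eta(y)\,\omega K\big].
\end{split}
\end{equation}
This is a quadratic form in $\eta$. We write $M_b$ when $\eta=|x|^{-b/2}$, and
\[
Q_b(v):=\frac12\iint G(\delta v)M_b\,dx\,dy,\qquad S_b(v):=\int|x|^{-b}g_v\,dx,\qquad W_b:=|x|^{-b}+|y|^{-b}.
\]
Let $\mathcal V_b$ be the set of functions $v\in W^{s,p}(\R^n)$ with $S_b(v)<\infty$. The next lemma shows that $Q_b$ is well defined on $\mathcal V_b$.

\begin{lemma}\label{basic}
{\rm(i)} If $|\eta|+|x||\nabla\eta|\le C|x|^{-b/2}$, then $|M_\eta|\le C'W_bK$. Here $C'$ depends only on $n$, $p$, $C$, and the constant in \eqref{mult}.

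{\rm(ii)} If $v\in\mathcal V_b$ and $\Lambda\ge16$, then
\[
\iint_{\{|y|\ge\Lambda|x|\}}G(\delta v)W_bK\le C\Lambda^{-\sigma/4}S_b(v),
\]
where $C$ depends only on $n$, $p$, and a lower bound for $s$.
\end{lemma}

\begin{proof}
(i) At $\lambda=0$ we have $\partial_\lambda\Phi_\lambda=\eta x$ and $\partial^2_\lambda\Phi_\lambda=(\mu+1-n)\eta^2x$. Join $x$ to $y$ by a path of length at most $C|x-y|$ which avoids the ball of radius $\min\{|x|,|y|\}$. We find that, at $\lambda=0$ and for $j=1,2$,
\begin{equation}\label{incr}
|\partial_\lambda^j\Phi_\lambda(x)-\partial_\lambda^j\Phi_\lambda(y)|\le CW_b^{j/2}|x-y| .
\end{equation}
With \eqref{jac}, this bounds the first term of \eqref{Meta}. For the second one we use \eqref{mult} and $|(x\cdot\nabla_x)^i(y\cdot\nabla_y)^jK|\le C\varrho^{-i-j}K$.

(ii) Let $L:=\sqrt\Lambda$ and $A_x:=\{z:L|x|\le|z|\le2L|x|\}$. We have $W_b\le2|x|^{-b}$. Average the inequality
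\[
G(\delta v)\le 2^{p-1}\big[G(v(x)-v(z))+G(v(z)-v(y))\big]
\]
over $z\in A_x$. The first term contributes at most $CL^{-\sigma}S_b(v)$, because
\[
|A_x|^{-1}\int_{\{|y|\ge\Lambda|x|\}}K(x-y)\,dy\le CL^{-\sigma}K(x-z).
\]
The second contributes at most $CL^{b-n}S_b(v)$, because $K(x-y)\le CK(z-y)$ and
\[
\int_{\{x\,:\,z\in A_x\}}|x|^{-b}|A_x|^{-1}dx\le CL^{b-n}|z|^{-b}.\qedhere
\]
\end{proof}

For a solution $u$ and $r>0$, put
\[
P_b:=\int|x|^{-b}F(u),\qquad T_{b,r}:=\int\max\{|x|,r\}^{-b}\big(g_u+F(u)\big).
\]

\begin{proposition}\label{potential}
Assume that, for some $\ep>0$, we have $Q_b\le\ep\mu S_b$ on $\mathcal V_b$. Let $u\in\mathcal V_b$ be a solution satisfying \eqref{M}. Suppose that $B_r\subset\Omega$, or that $0\in\partial\Omega$ and $r\le r_0$.

Then,
\[
(n-b)P_b\le2\ep S_b(u)+CT_{b,r}.
\]
The positive constants $r_0$ and $C$ depend only on $n,s,p,b,\mu,\omega,\ep$, and on $\Omega$ up to rigid motions.
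\end{proposition}

\begin{proof}
Replacing $u$ by $u(r\,\cdot)$ and $f$ by $r^\sigma f$, we may take $r=1$. In the boundary case, after a rotation, the rescaled domain agrees in $B_2$ with $\{x_n>\Gamma(x')\}$, where $\Gamma(0)=0$ and $\|\Gamma\|_{C^3(\R^{n-1})}\le Cr_0$. In the interior case let $\Gamma=0$. The map $\Xi(x):=x+\Gamma(x')e_n$ preserves volume. Hence $v:=u\circ\Xi$ satisfies \eqref{M} in $\Xi^{-1}(\Omega)$ for the energy $\tilde E$ with kernel
\[
\tilde K(x,y):=K(\Xi(x)-\Xi(y)).
\]
The set $\Xi^{-1}(\Omega)\cap B_1$ is a ball or a half-ball. Let $\tilde M_\eta$ be given by \eqref{Meta} with $\tilde K$ in place of $K$.

Suppose that $\eta$ is supported in $B_1$ and is as in Lemma~\ref{basic}(i). Then
\begin{equation}\label{curved}
|\tilde M_\eta-M_\eta|\le Cr_0W_bK .
\end{equation}
Indeed, \eqref{incr} holds for $(\Xi-\mathrm{id})\circ\Phi_\lambda$ and $j=0,1,2$ with an additional factor $r_0$. This uses three derivatives of $\Gamma$. Moreover, $|(x\cdot\nabla_x)^i(y\cdot\nabla_y)^j(\tilde K-K)|\le Cr_0\varrho^{-i-j}K$ for $i,j\in\{0,1\}$.

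We claim that
\begin{equation}\label{second}
\mu\int F(v)\dv(\eta^2x)\le\frac12\iint G(\delta v)\tilde M_\eta .
\end{equation}
Assume first that $\eta$ is supported in a closed annulus $A\subset B_1\setminus\{0\}$, and that $\omega$ vanishes for small $\varrho$. For small $\lambda$, the map $\Phi_\lambda$ is a diffeomorphism which preserves each ray and is the identity outside $A$. The functions $v_\pm:=v\circ\Phi_{\pm\lambda}^{-1}$ vanish outside $\Xi^{-1}(\Omega)$. By (A2), they converge uniformly to $v$ as $\lambda\to0$. Thus $\overline v:=\max\{v_+,v_-\}$ and $\underline v:=\min\{v_+,v_-\}$ are admissible in \eqref{M}. Set
\[
R:=G(\delta v_+)+G(\delta v_-)-G\big(v_+(x)-v_-(y)\big)-G\big(v_-(x)-v_+(y)\big).
\]
Since $G$ is convex, $R\ge0$ when $v_+-v_-$ has opposite signs at $x$ and $y$, and $R\le0$ otherwise. Therefore
\begin{equation}\label{lattice}
G(\delta\overline v)+G(\delta\underline v)=G(\delta v_+)+G(\delta v_-)-\max\{R,0\}.
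\end{equation}
As $\max\{R,0\}\ge\omega R$, property \eqref{M} gives
\begin{equation}\label{diff}
0\le\tilde E(v_+)+\tilde E(v_-)-2\tilde E(v)-\frac12\iint_{A\times A}\omega R\tilde K .
\end{equation}
We change variables in each term so that only $v$ appears. The last double integral becomes
\[
\iint_{A\times A}G(\delta v)\big[Z(\lambda,\lambda)+Z(-\lambda,-\lambda)-Z(\lambda,-\lambda)-Z(-\lambda,\lambda)\big],
\]
where $Z(\lambda,\lambda'):=(\omega\tilde K)(\Phi_\lambda(x),\Phi_{\lambda'}(y))J_\lambda(x)J_{\lambda'}(y)$. Note that
\[
\partial_\lambda\partial_{\lambda'}Z(0,0)=\sum_{i,j}\partial_{x_i}\partial_{y_j}\big[x_iy_j\,\eta(x)\eta(y)\,\omega\tilde K\big].
\]
Now divide \eqref{diff} by $\lambda^2$ and let $\lambda\to0$. The difference quotients of the kernels are bounded by a multiple of $K$. Using \eqref{jac}, we obtain \eqref{second}.

A general multiplier is the limit, as $\ell\to0$, of $\omega\,\chi(\varrho/\ell)$, where $\chi$ is a cut-off which vanishes near $0$ and equals $1$ on $[1,\infty)$. These functions satisfy \eqref{mult} uniformly in $\ell$. Next, let $\zeta\in C_c^\infty(B_1)$ be radial with $\zeta=1$ in $B_{1/2}$. The functions $|x|^{-b/2}\zeta(x)(1-\zeta(x/\ell))$ satisfy the hypothesis of Lemma~\ref{basic}(i) uniformly in $\ell$. By dominated convergence, \eqref{second} holds for every multiplier and for $\eta=|x|^{-b/2}\zeta$.

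With this choice, $\dv(\eta^2x)=(n-b)|x|^{-b}$ in $B_{1/2}$, and $M_\eta=M_b$ in $B_{1/2}\times B_{1/2}$. Any other pair with $|x|\le|y|$ satisfies $|y|\ge\Lambda|x|$ or $|x|\ge1/(2\Lambda)$. Also, $|\Xi(x)|/|x|$ and $\tilde K/K$ are $1+O(r_0)$. Hence \eqref{curved}, \eqref{second}, Lemma~\ref{basic}, and the bound $Q_b(v)\le\ep\mu S_b(v)$ give
\[
\mu(n-b)P_b\le\big(\ep\mu+Cr_0+C\Lambda^{-\sigma/4}\big)S_b(u)+C_\Lambda T_{b,1}.
\]
It remains to take $r_0$ small and $\Lambda$ large.
\end{proof}

\section{Upper bounds for the second variation}\label{S3}

We now verify the hypothesis of Proposition~\ref{potential}. The equation plays no role in this section.

\begin{proposition}\label{sign}
Let $\ep>0$. Assume one of the following:
\begin{itemize}
\item[(a)] $0\le a<2$;
\item[(b)] $p\le2$ and $0<a<4\sigma$;
\item[(c)] $p\ge2$, $0<n-p<4p/(p-1)$, and $s$ is close enough to $1$, depending only on $n$, $p$, $\ep$.
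\end{itemize}

Then, there exist $\mu\in(0,1]$ and a multiplier $\omega$ such that, for all $b>a$ close enough to $a$,
\[
Q_b\le\ep\mu S_b\quad\text{on }\mathcal V_b.
\]
\end{proposition}

In the variable $t=\log|x|$, the map $\Phi_\lambda$ becomes
\begin{equation}\label{phi}
\phi_\lambda(t)=t+\lambda\eta+\tfrac12(\mu-n)\lambda^2\eta^2+O(\lambda^3).
\end{equation}

\begin{proof}[Proof in case {\rm(a)}]
Let $t'=\log|y|$ and $h=t-t'$, and let $\vartheta$ be the angle between $x$ and $y$. Set
\[
D:=2\cosh h-2\cos\vartheta,\qquad\kappa:=(1-s)D^{-(n+\sigma)/2},\qquad k:=|x|^n|y|^nK=e^{a(t+t')/2}\kappa .
\]
Write $\eta_1=\eta(x)$ and $\eta_2=\eta(y)$. The first bracket in \eqref{Meta}, multiplied by $|x|^n|y|^n$, is $k(\phi_\lambda(t),\phi_\lambda(t'))\phi_\lambda'(t)\phi_\lambda'(t')$. By \eqref{phi}, its second derivative at $\lambda=0$ is
\[
\partial_t(\eta_1^2k_t)+\partial_{t'}(\eta_2^2k_{t'})+2\partial_t\partial_{t'}(\eta_1\eta_2k)+(\mu-n)\big[\partial_t(\eta_1^2k)+\partial_{t'}(\eta_2^2k)\big].
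\]
Since $k_t+k_{t'}=ak$, we get
\[
|x|^n|y|^nM_\eta=-\partial_t\partial_{t'}\Big[\big((\eta_1-\eta_2)^2+4\omega\eta_1\eta_2\big)k\Big]-(\sigma-\mu)\big[\partial_t(\eta_1^2k)+\partial_{t'}(\eta_2^2k)\big].
\]
For $\eta=|x|^{-a/2}$ this reads
\begin{equation}\label{Ma}
|x|^n|y|^nM_a=\partial_h^2\big[N+4\omega\kappa-(\sigma-\mu)\Theta\big],
\end{equation}
where
\[
N:=4\sinh^2\Big(\frac{ah}4\Big)\kappa,\qquad\Theta:=\int_{|h|}^\infty2\sinh\Big(\frac{a\xi}2\Big)\kappa(\xi,\vartheta)\,d\xi .
\]

We claim that
\begin{equation}\label{between}
N\le\sigma\Theta\le N+4\kappa .
\end{equation}
The three functions are even in $h$ and tend to $0$ at infinity. For $h>0$ we compute
\begin{align}
\partial_h(N-\sigma\Theta)&=(n+\sigma)\,\kappa\sinh\frac{ah}2\,\Big[1-\tanh\frac{ah}4\cdot\frac{2\sinh h}{D}\Big],\label{der}\\
\partial_h(N+4\kappa-\sigma\Theta)&=(n+\sigma)\,\kappa\sinh\frac{ah}2\,\Big[1-\coth\frac{ah}4\cdot\frac{2\sinh h}{D}\Big].\notag
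\end{align}
Here we assume $a>0$, as $N=\Theta=0$ otherwise. Since $\tanh\frac h2\le 2\sinh h/D\le\coth\frac h2$ and $a<2$, the first derivative is nonnegative and the second is nonpositive. This proves \eqref{between}.

Let $H\ge3$. For $0<h\le H+2$, the bracket in \eqref{der} is at least $1-\tanh\frac{ah}4\coth\frac h2\ge c_H>0$. The part of the integral defining $\Theta$ over $(H+2,\infty)$ is at most $C_H$ times the part over $(H+1,H+2)$. Integrating \eqref{der}, we find $\mu=\mu_H\in(0,1]$ such that
\[
\sigma\Theta-N\ge\mu\Theta\qquad\text{for }|h|\le H+1 .
\]
Let $\chi(h)$ be an even cut-off which equals $1$ for $|h|\le H$ and $0$ for $|h|\ge H+1$, with $C^2$ norm independent of $H$. Define
\[
\omega:=\frac{\sigma\Theta-N-\mu\chi\Theta}{4\kappa}.
\]
By the above, $0\le\omega\le1$.

Since $\varrho^2$ is comparable to $\min\{D,1\}$, the rest of \eqref{mult} amounts to $|\partial_h^j\omega|\le C\min\{D,1\}^{1-j/2}$ for $j\le2$. From $2\sinh\frac{a\xi}2\le\partial_\xi D(\xi,\vartheta)$ and $n+\sigma>2$ we get $\Theta\le CD\kappa$. For bounded $h$ it follows that
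\[
|\partial_h^j\Theta|+|\partial_h^jN|\le CD^{1-j/2}\kappa,\qquad|\partial_h^j\kappa|\le CD^{-j/2}\kappa ,
\]
which gives the required bounds. For large $h$ we have $2\sinh h/D=1+O(e^{-h})$, and this expansion can be differentiated. Hence the right-hand side of \eqref{der}, divided by $\kappa$, is bounded together with its derivative. As $\omega$ is bounded, so are $\partial_h\omega$ and $\partial_h^2\omega$. Thus $\omega$ is a multiplier.

By \eqref{Ma},
\[
|x|^n|y|^nM_a=\mu\,\partial_h^2\big[(1-\chi)\Theta\big].
\]
For $|h|\ge1$ we have $|\partial_h^j\Theta|\le Ce^{-\sigma|h|}$, while $|x|^n|y|^nW_aK=2\cosh(ah/2)\kappa\ge ce^{-\sigma|h|}$. So the ratio $\rho_b:=M_b/(W_bK)$ satisfies
\[
|\rho_a|\le C\mu\,\mathbf 1_{\{|h|\ge H\}},\qquad\text{with $C$ independent of $H$.}
\]
The function $\rho_b$ is homogeneous of degree $0$, and $|\rho_b|\le C_H$ by Lemma~\ref{basic}(i). On a fixed annulus, $M_\eta/K$ is a quadratic form in $\eta$ which is bounded with respect to the $C^1$ norm. Consequently, for every $H'$, we have $\rho_b\to\rho_a$ uniformly on $\{|h|\le H'\}$ as $b\to a$. Lemma~\ref{basic}(ii) now gives
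\[
Q_b\le\big(C\mu e^{-\sigma H/4}+C_He^{-\sigma H'/4}+o(1)\big)S_b\qquad\text{as }b\downarrow a .
\]
We choose $H$, then $H'$, and then $b$.
\end{proof}

In the other two cases we take $\omega=0$. We will use the factors $A:=e^{a(\phi_\lambda-t)}$ and $B:=\phi_\lambda'$. With $\eta'=d\eta/dt$, it follows from \eqref{phi} that, at $\lambda=0$,
\begin{equation}\label{AB}
\partial_\lambda^2(AB)=-(\sigma-\mu)(a\eta^2+2\eta\eta'),\qquad
\partial_\lambda^2(A/B)=2\eta'^2-(\sigma-\mu)(a\eta^2-2\eta\eta').
\end{equation}

\begin{proof}[Proof in case {\rm(b)}]
Choose $\mu$ with $a<4(\sigma-\mu)$, and note that $\sigma<2$. We first prove that, for $b>a$ close to $a$,
\begin{equation}\label{quad}
\iint|\delta w|^2M_b\le C(b-a)\iint|x|^{-b}|\delta w|^2K
\end{equation}
for every complex-valued $w\in H^{\sigma/2}(\R^n)$ for which the right-hand side is finite.

Write $X=(x,z)\in\R^n\times(0,\infty)$. Let $V$ be the Caffarelli--Silvestre extension \cite{CS} of $w$. It is the convolution of $w$ with the probability kernel $cz^\sigma|X|^{-n-\sigma}$. Recall that
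\[
\iint|\delta w|^2K=c_0\int z^{1-\sigma}|\nabla V|^2\,dX,
\]
with $c_0$ independent of $w$, and that $V$ minimizes the last integral among functions with trace $w$. Differentiating the kernel and using the Cauchy--Schwarz inequality, we get
\[
|\nabla V(x,z)|^2\le Cz^{2\sigma-2}\Big(\int\frac{|\delta w|\,dy}{(z+|x-y|)^{n+\sigma}}\Big)^2\le Cz^{\frac{3\sigma}2-2}\int\frac{|\delta w|^2\,dy}{(z+|x-y|)^{n+3\sigma/2}} .
\]
Integrating in $z$ and using $|X|\ge|x|$, we deduce
\begin{equation}\label{ext}
\int|X|^{-b}z^{1-\sigma}|\nabla V|^2\,dX\le C\iint|x|^{-b}|\delta w|^2K .
\end{equation}

Let $\eta$ be supported in an annulus, and let $\Phi_\lambda$ act on the half-space by $\log|X|\mapsto\phi_\lambda(\log|X|)$ along rays. The trace of $V\circ\Phi_\lambda^{-1}$ is $w\circ\Phi_\lambda^{-1}$. Splitting $\nabla V$ into its radial part $V_r$ and its tangential part $\nabla_TV$, we obtain
\[
\iint|\delta w|^2K\big(\Phi_\lambda(x)-\Phi_\lambda(y)\big)J_\lambda(x)J_\lambda(y)\le c_0\int z^{1-\sigma}\Big(AB\,|\nabla_TV|^2+\frac AB\,|V_r|^2\Big)dX .
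\]
Equality holds at $\lambda=0$, so the second derivatives at $\lambda=0$ satisfy the same inequality. In that inequality we let $\eta\to|x|^{-b/2}$, using cut-offs at $0$ and at infinity. This is justified by Lemma~\ref{basic}(i) and \eqref{ext}. By \eqref{AB}, $\iint|\delta w|^2M_b$ is at most
\[
c_0\int|X|^{-b}z^{1-\sigma}\Big\{(\sigma-\mu)(b-a)|\nabla_TV|^2+\Big(\frac{b^2}2-(\sigma-\mu)(a+b)\Big)|V_r|^2\Big\}dX .
\]
The coefficient of $|V_r|^2$ is negative for $b$ near $a$. Thus \eqref{ext} gives \eqref{quad}.

If $p=2$, take $w=v$. If $p<2$, apply \eqref{quad} to $w=e^{i\xi v}-1$ and integrate in $\xi$, using
\[
|t|^p=c_p\int_{\R}|e^{i\xi t}-1|^2\,\frac{d\xi}{|\xi|^{1+p}} .
\]
All the integrals converge absolutely, since $v\in\mathcal V_b$. In both cases $Q_b(v)\le C(b-a)S_b(v)$.
\end{proof}

\begin{proof}[Proof in case {\rm(c)}]
Let $a_1:=n-p$, and fix $\mu=\mu(n,p)$ with $a_1(p-1)\le4(p-\mu)$. We take $s$ near $1$ and $a<b\le a+1-s$, so that $0<b-a_1\le(p+1)(1-s)$. In this proof, $C$ depends only on $n$ and $p$.

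\emph{The kernel near the diagonal.} Let $0<\tau\le1/4$. By homogeneity and Taylor's formula, for $|z|\le\tau|x|$ we have
\begin{equation}\label{expand}
M_b(x,x+z)=|x|^{-b}K(z)\Big[m\Big(\frac x{|x|},\frac z{|z|}\Big)+O(\tau+1-s)\Big],
\end{equation}
where
\[
m(\theta,e):=\partial_\lambda^2\big|_{\lambda=0}\big[J_\lambda(\theta)^2\,|D\Phi_\lambda(\theta)e|^{-n-p}\big],\qquad\text{with }\eta=|x|^{-a_1/2}.
\]
We claim that
\begin{equation}\label{loc}
\int_{\mathbb S^{n-1}}|\xi\cdot e|^p\,m(\theta,e)\,de\le0\qquad\text{for all }\xi\in\R^n .
\end{equation}
Let $|\xi|=1$ and $q:=(\xi\cdot\theta)^2$. For a matrix $L$ with positive determinant, the substitution $e\mapsto Le/|Le|$ gives
\[
\det L\int_{\mathbb S^{n-1}}|\xi\cdot e|^p|Le|^{-n-p}\,de=c_{n,p}|L^{-T}\xi|^p .
\]
Hence the integral in \eqref{loc} is a positive multiple of $\partial_\lambda^2[AB\,\psi(B)]$ at $\lambda=0$. Here $\psi(B):=(1-q+qB^{-2})^{p/2}$, and $A$, $B$ are computed with $(a_1,p)$ in place of $(a,\sigma)$. At $\lambda=0$ and $t=0$,
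\[
\partial_\lambda(AB)=\frac{a_1}2,\qquad\partial^2_\lambda(AB)=0,\qquad\partial_\lambda B=-\frac{a_1}2,\qquad\partial_\lambda^2B=a_1(n-\mu).
\]
Moreover $\psi'(1)=-pq$ and $\psi''(1)=3pq+p(p-2)q^2$. Therefore
\[
\partial_\lambda^2[AB\,\psi(B)]=pq\,a_1\Big[\frac{a_1}4\big(1+(p-2)q\big)-(p-\mu)\Big]\le0,
\]
which is \eqref{loc}.

\emph{Second differences are small.} Write $S:=S_b(v)$, $\Delta_zv:=v(x+z)-v(x)$, $\Delta_z^2v:=\Delta_zv+\Delta_{-z}v$, and
\[
\langle Y\rangle_\tau:=\iint_{\{|z|\le\tau|x|\}}Y(x,z)\,|x|^{-b}K(z)\,dx\,dz .
\]
Since $p\ge2$, Clarkson's inequality gives
\[
|\Delta_z^2v|^p\le2^{p-1}\big(|\Delta_zv|^p+|\Delta_{-z}v|^p\big)-|v(x+z)-v(x-z)|^p .
\]
The change of variables $(x,z)\mapsto(x-z,2z)$ shows that
\[
\big\langle|v(x+z)-v(x-z)|^p\big\rangle_{2\tau}\ge2^\sigma(1+\tau)^{-b}\big\langle|\Delta_zv|^p\big\rangle_{2\tau},
\]
because the image of $\{|z|\le2\tau|x|\}$ contains this same set. It follows that
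\begin{equation}\label{clarkson}
\big\langle|\Delta^2_zv|^p\big\rangle_{2\tau}\le\big(2^p-2^\sigma(1+\tau)^{-b}\big)\,pS\le C(\tau+1-s)S .
\end{equation}

\emph{Linear approximation.} Let $v_\ell$ be the convolution of $v$ with an even mollifier supported in $B_\ell$, and let $\beta(x,\ell)$ be the average of $|\Delta_{z'}^2v(x)|^p$ over $z'\in B_\ell$. The mollifier and its second derivatives are even, and the latter have integral zero. Hence
\[
|v-v_\ell|^p+\ell^{2p}|D^2v_\ell|^p\le C\beta(\cdot,\ell).
\]
So the remainder $\mathcal R(x,z):=\Delta_zv(x)-z\cdot\nabla v_{|z|}(x)$ satisfies
\[
|\mathcal R|^p\le C\Big(\beta(x,|z|)+\beta(x+z,|z|)+\int_0^1\beta(x+tz,|z|)\,dt\Big).
\]
We translate in $x$ and use $\int_{\{|z|\ge|z'|\}}|z|^{-n}K(z)\,dz\le CK(z')$. With \eqref{clarkson}, this gives
\[
\langle|\mathcal R|^p\rangle_\tau\le C\big\langle|\Delta_z^2v|^p\big\rangle_{2\tau}\le C(\tau+1-s)S .
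\]
By \eqref{loc} and polar coordinates in $z$, we have $\langle m\,|z\cdot\nabla v_{|z|}|^p\rangle_\tau\le0$. Hence, by H\"older's inequality and \eqref{expand}, the pairs with $|x-y|\le\tau|x|$ contribute at most $C(\tau+1-s)^{1/p}S$ to $Q_b(v)$.

\emph{The remaining pairs.} Those with $|y|\ge\Lambda|x|$ or $|x|\ge\Lambda|y|$ contribute at most $C\Lambda^{-\sigma/4}S$, by Lemma~\ref{basic}. For any other pair with $|x-y|>\tau|x|$, let $R=2^j$ satisfy $R/2\le\max\{|x|,|y|\}<R$. Then $|M_b|\le C_{\tau,\Lambda}(1-s)R^{-b-n-\sigma}$. By the Poincar\'e inequality (A3), these pairs contribute at most
\[
C_{\tau,\Lambda}(1-s)\sum_{j\in\mathbb Z}2^{-jb}\int_{B_{2^j}}g_v\le C_{\tau,\Lambda}(1-s)S .
\]
Altogether,
\[
Q_b(v)\le\big(C(\tau+1-s)^{1/p}+C\Lambda^{-\sigma/4}+C_{\tau,\Lambda}(1-s)\big)S .
\]
We choose $\tau$ and $\Lambda$, and then $s$.
\end{proof}

\section{Decay of the energy}\label{S4}

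We next bound $S_b(u)$ by $P_b$. We call a constant \emph{robust} if it depends only on $n,s,p$ and, when $n>p\ge2$, can be taken independent of $s$ for $s$ close to $1$. Let $r_\Omega>0$ be such that $\Omega$ has an exterior tangent ball of radius $2r_\Omega$ at each boundary point.

\begin{lemma}\label{reverse}
Let $a\ge0$. There are robust constants $\gamma\in(0,\sigma/2]$ and $C_*$ with the following property. Let $u$ be a solution satisfying \eqref{M}. Suppose that $B_r\subset\Omega$, or that $0\in\partial\Omega$ and $r\le r_\Omega$.

Then, for $a<b\le a+\gamma/2$,
\[
S_b(u)\le C_*(P_b+T_{b,r})<\infty .
\]
\end{lemma}

\begin{proof}
For $R\le r$, let $v$ minimize $\E$ among the functions equal to $u$ outside $B_R\cap\Omega$. By comparison, $0\le v\le u$. Thus \eqref{M} and the minimality of $v$ give
\[
\E(u)-\E(v)\le\int_{B_R}F(u),\qquad\int_{B_R}g_v\le2\int_{B_R}g_u .
\]
Set
\begin{equation}\label{breg}
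\mathcal D(t,t'):=G(t)-G(t')-G'(t')(t-t')\ge0 .
\end{equation}
The equation for $v$ yields $\E(u)-\E(v)=\frac12\iint\mathcal D(\delta u,\delta v)K$. Also $G(t)\le C_p\big(G(t')+\mathcal D(t,t')\big)$, since both sides are $p$-homogeneous and the right-hand side vanishes only at the origin. Let $\mathcal G(\rho):=\int_{B_\rho}g_u$. Lemma~\ref{harmonic} now gives, for $0<\theta<1$,
\[
\mathcal G(\theta R)\le C_1\theta^{a+\gamma}\mathcal G(R)+C_1\int_{B_R}F(u),
\]
with robust constants. Fix $\theta$ with $C_1\theta^{\gamma/2}\le1/2$. Then
\[
(\theta R)^{-b}\mathcal G(\theta R)\le\tfrac12R^{-b}\mathcal G(R)+C_1\theta^{-n}R^{-b}\int_{B_R}F(u).
\]
Let $I(\rho_1,\rho_2):=b\int_{\rho_1}^{\rho_2}\rho^{-b-1}\mathcal G(\rho)\,d\rho$. Integrate the last inequality against $b\,dR/R$ over $(\ell,r)$, absorb, and let $\ell\to0$. We obtain
\[
I(0,\theta r)\le I(\theta r,\infty)+2C_1\theta^{-n}P_b .
\]
By Fubini's theorem, $I(0,\infty)=S_b(u)$ and $I(\theta r,\infty)\le\theta^{-n}T_{b,r}$. Finally, $P_b<\infty$ because $F(u)$ is bounded with compact support and $b<n$.
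\end{proof}

\begin{proposition}\label{holder}
Let $n$, $s$, $p$, and $\Omega$ be as in Theorem~\ref{main}, and let $u$ be a solution satisfying \eqref{M}.

Then, $\|u\|_{C^\alpha(\R^n)}\le C\,\E(u)^{1/p}$, with $\alpha$ and $C$ as in that theorem.
\end{proposition}

\begin{proof}
If $a<0$, this is the Morrey embedding. Assume that $a\ge0$. In case (c) of the theorem we may suppose that $n>p$, since otherwise (a) holds for $s$ near $1$.

We apply Proposition~\ref{sign} with $\ep:=\min\{\sigma,1\}/(8C_*)$. In case (c) this number does not depend on $s$ near $1$, and this determines $s_0(n,p)$. Fix $b\in(a,a+\gamma/2]$ as in that proposition. Since $n-b\ge\sigma/2$, Proposition~\ref{potential} gives $P_b\le S_b(u)/(2C_*)+CT_{b,r}$. We combine this with Lemma~\ref{reverse} and translate the origin to a point $x_0$. The result is
\begin{equation}\label{weighted}
\int|x-x_0|^{-b}\big(g_u+F(u)\big)\le C\int\max\{|x-x_0|,r\}^{-b}\big(g_u+F(u)\big),
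\end{equation}
valid if $B_r(x_0)\subset\Omega$, or if $x_0\in\partial\Omega$ and $r=\min\{r_0,r_\Omega\}$.

For $x_0\in\partial\Omega$, the right-hand side is at most $C\E(u)$ by \eqref{FE}. For $x_0\in\Omega$, let $z$ be a nearest boundary point and $r=|x_0-z|$. Then $|x-z|\le2\max\{|x-x_0|,r\}$, and so the right-hand side of \eqref{weighted} is controlled by the estimate at $z$. It follows that $\int_{B_\rho(x_0)}g_u\le C\rho^b\E(u)$ for all $x_0\in\overline\Omega$ and $\rho>0$. By (A3),
\[
\rho^{-n}\int_{B_\rho(x_0)}|u-u_{B_\rho(x_0)}|^p\le C\rho^{b-a}\E(u).
\]
Since $u$ vanishes outside $\Omega$, this extends to all balls of $\R^n$. Campanato's theorem gives the result with $\alpha=(b-a)/p$.
\end{proof}

\section{$W^{s,p}$ control by the supremum}\label{S5}

Here $n\ge2$, $s$, and $p$ are arbitrary. Let $d:=\dist(\cdot,\R^n\setminus\Omega)$, let $\nu$ be the inner unit normal, and set
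\[
\beta(z):=\liminf_{t\downarrow0}t^{-s}u(z+t\nu(z))\qquad\text{for }z\in\partial\Omega .
\]
This is the boundary quantity which appears in the Pohozaev identity; see Ortega \cite{Or} for a range of $s$ and $p$. We need only an upper bound for it, which we derive from \eqref{M}.

\begin{proposition}\label{supcontrol}
Let $u$ be a solution satisfying \eqref{M}.

Then, $\int_\Omega f(u)\le C\E(u)^{(p-1)/p}$ and $\E(u)\le C\|u\|_{L^\infty}^p$, where $C$ depends only on $n,s,p,\Omega$.
\end{proposition}

\begin{proof}
The second inequality follows from the first one and \eqref{FE}. We prove the first in three steps. The constants $c_u$ and $C_u$ may depend on $u$ and $f$; they only affect terms which vanish in the limit.

\emph{Step 1. We show that $\int_{\partial\Omega}\beta^p\le C\E(u)$.} Let $X\in C^1_c(\R^n;\R^n)$ agree near $\partial\Omega$ with the gradient of the signed distance, taken positive in $\Omega$. For small $\tau>0$, let $w:=u\circ(\mathrm{id}+\tau X)^{-1}$. Then $w=0$ in $\{d\le\tau\}$. A change of variables and \eqref{FE} give
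\[
E(w)\le E(u)+C\tau\E(u).
\]
Let $\overline w:=\max\{w,u/2\}$ and $\underline w:=\min\{w,u/2\}$. For small $\tau$ we may use $\overline w$ in \eqref{M}. By $F(\overline w)\ge F(w)$ and \eqref{lattice},
\[
E(u)\le E(\overline w)\le E(w)+\E(u/2)-\E(\underline w).
\]
With the notation \eqref{breg} and the equation for $u$, we deduce
\[
C\tau\E(u)\ge\E(\underline w)-\E(u/2)=\frac12\iint\mathcal D\big(\delta\underline w,\tfrac12\delta u\big)K-2^{1-p}\int f(u)\big(\tfrac u2-w\big)_+ .
\]
If $0<d(x)<\tau$ and $y\notin\Omega$, then $\mathcal D(\delta\underline w,\frac12\delta u)=(1-\frac1p)(u(x)/2)^p$. Hence the double integral is at least $c\int_{\{0<d<\tau\}}u^pd^{-\sigma}$. By (A2), $|u-w|\le C_u\tau^s$ and $u\ge c_ud^s$. So $\{w<u/2\}\subset\{0<d<C_u\tau\}$, and the last integral is at most $C_u\tau^{1+s}$. Thus
\[
\limsup_{\tau\to0}\frac1\tau\int_{\{0<d<\tau\}}\Big(\frac u{d^s}\Big)^p\le C\E(u).
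\]
Fatou's lemma completes this step.

\emph{Step 2. We show that $\int_\Omega u^{p-1}d^{-\sigma}\le C\E(u)^{(p-1)/p}$.} We use a barrier modified away from the region of comparison, as in \cite{IMS}. Let $z\in\partial\Omega$ and $0<\ell\le\ell_0$, with $\ell_0$ small depending on $\Omega$. Set
\[
B:=B_\ell(z+\ell\nu(z)),\qquad A_z:=\{y\in B_{8\ell}(z):3\ell<d(y)<6\ell\},\qquad m^{p-1}:=\ell^{-n}\int_{A_z}u^{p-1}.
\]
Let $\psi\in W^{s,p}_0(B)$ solve $\Lp\psi=\ell^{-\sigma}$ in $B$. By (A2) and scaling, $c(\dist(\cdot,\partial B)/\ell)^s\le\psi\le C$ in $B$. For $c_1>0$, the function $v:=c_1m\psi+u\mathbf 1_{A_z}$ satisfies, weakly in $B$,
\[
\Lp v(x)=(c_1m)^{p-1}\ell^{-\sigma}+\int_{A_z}\big[G'(v(x)-u(y))-G'(v(x))\big]K(x-y)\,dy .
\]
The bracket is at most $v(x)^{p-1}-(u(y)/2)^{p-1}$, as one sees by distinguishing whether $u(y)\ge2v(x)$ or not. On $B\times A_z$ the kernel is comparable to $\ell^{-n-\sigma}$. Hence
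\[
\Lp v\le(Cc_1^{p-1}-c)\,m^{p-1}\ell^{-\sigma}\le0\quad\text{in }B,
\]
if $c_1$ is small, depending only on $n,s,p$. By comparison, $v\le u$. This gives $m\le C\ell^s\beta(z)$.

Each $y$ with $3\ell<d(y)<6\ell$ belongs to $A_z$ for a set of $z\in\partial\Omega$ of area at least $c\ell^{n-1}$. Therefore
\[
\int_{\{3\ell<d<6\ell\}}\frac{u^{p-1}}{d^{\sigma}}\le C\ell^{1-n-\sigma}\int_{\partial\Omega}\int_{A_z}u^{p-1}\le C\ell^{1-s}\int_{\partial\Omega}\beta^{p-1}.
\]
We sum over $\ell=2^{-j}\ell_0$ and use Step 1. The integral over $\{d>6\ell_0\}$ is controlled by means of $\|u\|_{L^p}^p\le C\E(u)$.

\emph{Step 3.} Test the equation with $\zeta_\tau:=\min\{1,d/\tau\}$. As $\tau\to0$, these functions are bounded in $BV$ and converge to $\mathbf 1_\Omega$ in $L^1$, hence in $W^{s,1}(\R^n)$. By (A2), $|G'(\delta u)|K\le C_u|x-y|^{-n-s}$. We may thus pass to the limit and obtain
\[
\int_\Omega f(u)=\int_\Omega\int_{\R^n\setminus\Omega}u(x)^{p-1}K(x-y)\,dy\,dx\le C\int_\Omega u^{p-1}d^{-\sigma}.
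\]
Step 2 concludes the proof.
\end{proof}

\section{Proof of the main results}\label{S6}

To pass from \eqref{M} to minimal solutions we minimize a truncated energy, as in \cite{CSa,Zh}. Truncating slightly above the solution provides the margin $\ep_0$.

\begin{lemma}\label{approx}
Let $u$ be the minimal solution of \eqref{P}.

Then, for each $\theta\in(0,1)$, the problem with nonlinearity $\theta f$ has a solution $w_\theta\le u$ which satisfies \eqref{M}. As $\theta\to1$, we have $w_\theta\to u$ uniformly and weakly in $\Wo$.
\end{lemma}

\begin{proof}
Since $f$ is positive and continuous, there is $\ep_0>0$ such that $\theta f(t+\ep_0)\le f(t)$ for $0\le t\le\|u\|_{L^\infty}$. Let
\[
\tilde f(x,t):=\theta f\big(\min\{t_+,u(x)+\ep_0\}\big),
\]
so that $0<\tilde f(x,t)\le f(u(x))$. Let $w_\theta$ minimize $\E(w)-\int_\Omega\int_0^{w(x)}\tilde f(x,t)\,dt\,dx$ in $\Wo$. By comparison, $0\le w_\theta\le u$, and hence $\Lp w_\theta=\theta f(w_\theta)$. For $0\le w\le u+\ep_0$, the truncated energy is the energy associated with $\theta f$. This gives \eqref{M}.

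The right-hand sides $\theta f(w_\theta)$ are uniformly bounded. So the $w_\theta$ are bounded in $\Wo$ and, by (A2), in $C^s(\R^n)$. Let $w$ be a uniform and weak limit along a sequence $\theta\to1$. The functions $G'(\delta w_\theta)$ converge pointwise and are bounded in $L^{p/(p-1)}(K\,dx\,dy)$, so they converge weakly. Thus $w$ solves \eqref{P}. Since $w\le u$ and $u$ is minimal, $w=u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
Apply Proposition~\ref{supcontrol} to $w_\theta$ and let $\theta\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions \ref{holder} and \ref{supcontrol},
\[
\|w_\theta\|_{C^\alpha(\R^n)}+\E(w_\theta)^{1/p}\le C\|w_\theta\|_{L^\infty}.
\]
In particular, $w_\theta\ge\frac12\|w_\theta\|_{L^\infty}$ in a ball of radius $(2C)^{-1/\alpha}$ around a maximum point. Hence $\|w_\theta\|_{L^\infty}\le C\|w_\theta\|_{L^1}\le C\|u\|_{L^1}$. Letting $\theta\to1$ gives \eqref{mainest}.
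\end{proof}

\begin{proof}[Proof of Corollary~\ref{extremal}]
Let $\lambda^\star/2<\lambda<\lambda^\star$. Theorem~\ref{main}, applied to $\lambda f$, gives
\[
\lambda\int_\Omega u_\lambda f(u_\lambda)=p\,\E(u_\lambda)\le C\int_\Omega u_\lambda^p ,
\]
with $C$ independent of $\lambda$. By \eqref{super}, $\frac{\lambda^\star}2tf(t)\ge2Ct^p-C'$ for some $C'$ and all $t\ge0$. So $u_\lambda$ is bounded in $L^p(\Omega)$, and by \eqref{mainest} also in $C^\alpha(\R^n)\cap\Wo$. We pass to the limit in the equation as in Lemma~\ref{approx}. Finally, (A2) gives $u^\star\in C^s(\R^n)$.
\end{proof}

\appendix
\section{Auxiliary results on the fractional $p$-Laplacian}\label{App}

We use the following known facts.

\smallskip
\noindent(A1) \emph{Comparison} \cite[Proposition 2.10]{IMS}. Let $U$ be bounded and open. Let $v$ and $w$ be of class $W^{s,p}$ near $\overline U$, with $|v|^{p-1}$ and $|w|^{p-1}$ integrable against $(1+|x|)^{-n-\sigma}$. If $\Lp v\le\Lp w$ weakly in $U$ and $v\le w$ outside $U$, then $v\le w$.

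\smallskip
\noindent(A2) \emph{Boundary behavior.} Let $U$ be a bounded $C^{1,1}$ domain, and let $w\in W^{s,p}_0(U)$ solve $\Lp w=\varphi\in L^\infty(U)$. Then $\|w\|_{C^s(\R^n)}\le C\|\varphi\|_{L^\infty}^{1/(p-1)}$, with $C=C(n,s,p,U)$ \cite[Theorem 2.7]{IM}. If $\varphi>0$, then $w\ge c_w\dist(\cdot,\partial U)^s$ in $U$ for some $c_w>0$ \cite[Theorem 2.6]{IMP}.

\smallskip
\noindent(A3) \emph{Poincar\'e inequality} \cite{BBM,Po}. If $w_{B_R}$ denotes the average of $w$ in $B_R$, then
\[
\int_{B_R}|w-w_{B_R}|^p\le CR^\sigma\iint_{B_R\times B_R}|\delta w|^pK,
\]
where $C=C(n,s,p)$ stays bounded as $s\to1$.

\smallskip
\noindent(A4) \emph{Interior estimates} \cite{DKP,Co}. Let $\mathcal N(w)^p:=\int_{B_1}|w|^p+\int_{\R^n\setminus B_1}|w(y)|^pK(y)\,dy$. If $\Lp w\le0$ in $B_1$, then $\sup_{B_{1/2}}w\le C\mathcal N(w)$. If $\Lp w=0$ in $B_1$, then $\|w\|_{C^{\gamma_0}(B_{1/2})}\le C\mathcal N(w)$. The constants $C$ and $\gamma_0>0$ depend only on $n,s,p$. When $n>p$, they are uniform as $s\to1$ \cite{Co}. (These papers use a tail with exponent $p-1$, which $\mathcal N$ controls by H\"older's inequality.)

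\smallskip
We need the following consequence, including the uniformity in $s$ at boundary points.

\begin{lemma}\label{harmonic}
Suppose that $B_R\subset\Omega$, or that $0\in\partial\Omega$ and $R\le r_\Omega$. Let $0\le v\in\Wo$ minimize $\E$ among the functions equal to $v$ outside $B_R\cap\Omega$.

Then,
\[
\int_{B_\rho}g_v\le C\Big(\frac\rho R\Big)^{a+\gamma}\int_{B_R}g_v\qquad\text{for }0<\rho\le R,
\]
with robust constants $C$ and $\gamma\in(0,\sigma/2]$.
\end{lemma}

\begin{proof}
We may assume that $R=1$, $\int_{B_1}g_v=1$, and $\rho\le1/8$. Put $w:=v-v(0)$ in the interior case and $w:=v$ in the boundary case. We claim that, for a robust $\gamma_0\le s/2$,
\begin{equation}\label{osc}
\mathcal N(w)\le C\qquad\text{and}\qquad|w(x)|\le C|x|^{\gamma_0}\quad\text{in }B_{1/2}.
\end{equation}
By (A3) and Jensen's inequality, $\mathcal N(v-v_{B_1})\le C$. In the interior case, \eqref{osc} follows from (A4).

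In the boundary case we may assume that $v=0$ in $B_2(-2e_n)\subset\R^n\setminus\Omega$. Thus $|v_{B_1}|\le C$ and $\mathcal N(v)\le C$. For $\varphi\ge0$ supported in $B_1$ we have $\E(v)\le\E((v-\varphi)_+)\le\E(v-\varphi)$. So $v$ is a subsolution in $B_1$, and $v\le C$ in $B_{1/2}$ by (A4). It follows that
\[
\Lp(v\mathbf 1_{B_{1/2}})\le C\quad\text{in }\Omega\cap B_{1/4}.
\]
Let $r_1:=1/(8n)$. By comparison, $v\le C\psi$ in $B_{1/2}$ for any $\psi\ge0$ such that
\begin{equation}\label{barrier}
\Lp\psi\ge c\ \text{ in }\Omega\cap B_{r_1},\qquad\psi\ge c\ \text{ in }\Omega\cap(B_{1/2}\setminus B_{r_1}).
\end{equation}
For fixed $s$, we take the solution of $\Lp\psi=1$ in $\{1<|x+e_n|<3\}$ with zero exterior values. By (A2), it satisfies \eqref{barrier} and $\psi\le C|x|^s$.

For $p\ge2$ and $s$ near $1$, we take instead $\psi:=(|x+e_n|-1+\tau)_+^{1/2}$ with $0<\tau<r_1$. This function is smooth near $\overline\Omega$. Given $x\in\Omega\cap B_{r_1}$, let $\ell:=\psi(x)^2\le2r_1$ and $\psi_\ell(z):=\ell^{-1/2}\psi(x+\ell z)$. The functions $\psi_\ell$ are uniformly bounded in $C^3(B_{1/2})$. They satisfy $\psi_\ell\le(1+|z|)^{1/2}$ and
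\[
-\Delta_p\psi_\ell(0)\ge2^{-p}\big(p-1-2(n-1)\ell\big)\ge2^{-p-1}.
\]
Since $G'\in C^1$, Taylor's formula shows that $\Lp\psi_\ell(0)\to-c_{n,p}\Delta_p\psi_\ell(0)$ as $s\to1$, uniformly over this family. Hence $\Lp\psi(x)\ge c\ell^{(p-1)/2-\sigma}\ge c$ for $s$ near $1$. So \eqref{barrier} holds with $c$ independent of $s$ and $\tau$. Letting $\tau\to0$, we get $v\le C|x|^{1/2}$. This proves \eqref{osc}.

Finally, let $\zeta$ be a cut-off between $B_\rho$ and $B_{2\rho}$. Testing the equation with $\zeta^pw$ and using Young's inequality, we find
\[
\int_{B_\rho}g_v\le C\iint|w(x)|^p|\delta\zeta|^pK\le C\rho^{-\sigma}\int_{B_{4\rho}}|w|^p+C\rho^n\int_{\R^n\setminus B_{4\rho}}|w(x)|^pK(x)\,dx .
\]
By \eqref{osc}, this is at most $C\rho^{a+p\gamma_0}$. We take $\gamma=p\gamma_0$.
\end{proof}

\end{document}
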